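\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\g{\mathfrak g}\def\l{\mathfrak l}\def\m{\mathfrak m}\def\n{\mathfrak n}
\def\t{\mathfrak t}\def\a{\mathfrak a}\def\cc{\mathfrak c}
\def\sl{\mathfrak{sl}}\def\so{\mathfrak{so}}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\O{\mathcal O}\def\S{\mathcal S}
\def\U{\mathcal U}\def\M{\mathcal M}\def\D{\mathcal D}\def\E{\mathcal E}
\def\gr{\mathrm{gr}\,}\def\rk{\mathrm{rk}}\def\mult{\mathrm{mult}}
\def\End{\mathrm{End}\,}\def\cl{\mathrm{cl}}\def\ab{\mathrm{ab}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\begin{document}
\title{Completely prime primitive ideals for exceptional Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be an exceptional simple Lie algebra over $\C$. One-dimensional representations of the finite $W$-algebras $U(\g,e)$ give completely prime primitive ideals of $U(\g)$. We determine all the other completely prime primitive ideals. There are none in types $\sf G_2$ and $\sf E_6$. In types $\sf F_4$, $\sf E_7$ and $\sf E_8$ they belong to fourteen nilpotent orbits and are obtained from fifteen ideals by parabolic induction. As a consequence, the completely prime primitive ideals associated with rigid orbits are multiplicity free, with exactly five exceptions.
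\end{abstract}
\maketitle

\section{\bf Introduction}
Let $G$ be a simply connected simple algebraic group over $\C$ with Lie algebra $\g$. For a nilpotent orbit $\O\subset\g$, let $\mathcal X_\O$ be the set of primitive ideals of $U(\g)$ with associated variety $\overline\O$. An ideal $I\in\mathcal X_\O$ is {\it completely prime} if $U(\g)/I$ is a domain, that is, if its Goldie rank $\rk(U(\g)/I)$ is $1$. It is {\it multiplicity free} if the multiplicity $\mult(U(\g)/I)$ of $\O$ is $1$.

Let $e\in\O$. Skryabin's equivalence attaches an ideal $I_V\in\mathcal X_\O$ to each finite dimensional irreducible module $V$ over the finite $W$-algebra $U(\g,e)$, and all of $\mathcal X_\O$ arises in this way. The component group $\Gamma$ of the centraliser of $e$ in the adjoint group acts on the set $\E$ of one-dimensional modules. For $V\in\E$ the ideal $I_V$ is completely prime; following \cite{GTW} we call it a {\it Losev--Premet ideal}. The multiplicity-free ideals correspond to $\E^\Gamma$.

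The main theorem of Premet's paper \cite{P14} states that $\E^\Gamma\ne\varnothing$, and that for $e$ rigid $\E=\E^\Gamma$, this set being a point exactly when $\g_e$ is perfect. In the other rigid cases it has two points, the last two cases being settled by Premet and Stewart \cite{PS}. For induced orbits, $\E$ was studied in \cite{PT,BrG,To,GTW}.

In type $\sf A$ there are no other completely prime primitive ideals \cite{Mo,P11}. In general there are: see \cite[Remark~4.3]{P11} for examples in $\mathfrak{sp}_{2n}$, and \cite{Mc} for maximal ideals in classical types. Problem~3 at the end of \cite{P14} asks for the rigid orbits all of whose completely prime ideals are multiplicity free, and whether every rigid orbit is of this kind. For exceptional $\g$ we answer this question, and the corresponding one for every orbit.

\medskip
\noindent{\bf Theorem A.} {\it Let $\g$ be exceptional. A primitive ideal of $U(\g)$ is completely prime if and only if it is a Losev--Premet ideal, or it is induced from a Levi subalgebra $\m$ (possibly $\m=\g$), starting from one of the fifteen ideals of $U([\m,\m])$ in Table~1 and a character of the centre of $\m$.

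In types $\sf G_2$ and $\sf E_6$ only Losev--Premet ideals occur. In the remaining types, other completely prime ideals occur for exactly the fourteen orbits of Table~3.}

\medskip
Each of the fifteen ideals is $I_V$ for a module $V$ which restricts to the natural module of a simple ideal $\a$ of the reductive centraliser. We have $\a\cong\sl_3$ for $\sf D_4(a_1)+A_2$ and $\a\cong\sl_2$ otherwise. Table~1 names $\a$ by its Dynkin index; two indices stand for two ideals.

\begin{center}\small
{\sc Table 1}\\[2pt]
\begin{tabular}{|c|c|c|c|}\hline
$[\m,\m]$&orbit&index of $\a$&induced orbits\\\hline
$\sf C_3$&$(2^3)$&8&$\sf B_3$ in $\sf F_4$\\
$\sf D_6$&$(3^3,1^3)$&2, 6&$\sf D_5(a_1)+A_1$ in $\sf E_7$, $\sf D_7(a_1)$ in $\sf E_8$\\
$\sf D_7$&$(3^3,1^5)$&6&$\sf A_6$ in $\sf E_8$\\
$\sf F_4$&$\sf A_1+\widetilde A_1$&8&\\
$\sf E_7$&$\sf A_2+2A_1$&2, 6&$\sf D_5(a_1)+A_1$ in $\sf E_8$\\
$\sf E_7$&$\sf A_3+A_2+A_1$&24&$\sf D_5+A_2$ in $\sf E_8$\\
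$\sf E_8$&$\sf A_2+2A_1$&6&\\
$\sf E_8$&$\sf A_3+A_2+A_1$&24&\\
$\sf E_8$&$\sf D_4(a_1)+A_2$&6&\\
$\sf E_8$&$\sf A_4+2A_1$&2&\\
$\sf E_8$&$\sf A_4+A_2$&1, 15&\\
$\sf E_8$&$\sf A_6$&1&\\\hline
\end{tabular}
\end{center}

For rigid orbits we obtain the following strengthening of Premet's theorem.

\medskip
\noindent{\bf Theorem B.} {\it Let $\O$ be a rigid orbit in an exceptional Lie algebra. Every completely prime ideal in $\mathcal X_\O$ is multiplicity free, except for five ideals of multiplicity $4$: one for $\sf(F_4,A_1+\widetilde A_1)$, two for $\sf(E_7,A_2+2A_1)$, and one each for $\sf(E_8,A_2+2A_1)$ and $\sf(E_8,A_3+A_2+A_1)$. Hence $\mathcal X_\O$ contains a unique completely prime ideal if and only if $\g_e$ is perfect and $\O$ is none of these four orbits.}

\medskip
Duflo realisations of the five ideals are given in Subsection~5.1. We add nothing to the description of $\E$ itself for induced orbits.

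The closest earlier work is that of Losev and Panin \cite{LP}. They bounded Goldie ranks from above in terms of Schur multipliers and conjectured that their bound is exact. We need the equality and prove it in Section~3. That proof combines Premet's reduction modulo $p$ \cite{P11} with equivariant $K$-theory, which was applied to primitive quotients in \cite{HP}. Section~4 then eliminates all but fourteen orbits. Section~5 constructs the fifteen ideals, mostly by the highest weight method of \cite{Lo2,P14}. Section~6 shows that nothing is missing, by adapting the use of $\g_e/[\g_e,\g_e]$ in \cite{PT} to modules of dimension $2$ and $3$. We rely on the tables of centralisers in \cite{Al,LT,dG}.

\section{\bf Preliminaries and recollections}
\subsection{}
Fix an $\sl_2$-triple $\{e,h,f\}$, and let $\g=\bigoplus\g(i)$ be the grading given by $h$. Put
$$C=G_e\cap G_f,\quad \cc=\g_e(0),\quad \n=\textstyle\bigoplus_{i>0}\g_e(i),\quad \n^\ab=\n/[\n,\n],\quad \S=e+\g_f .$$
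Thus $\Gamma=C/C^\circ Z(G)$. Let $\t_e$ be a Cartan subalgebra of $\cc$ and $\l$ its centraliser in $\g$. We write $[n]$ for the irreducible $\sl_2$-module of dimension $n$.

There is a $C$-equivariant linear map $\Theta\colon\g_e\to U(\g,e)$, a Lie homomorphism on $\cc$, such that ordered monomials in the image of a basis form a basis \cite{P07}. For $v\in\g_e(i)$, the element $\Theta(v)$ has Kazhdan degree $i+2$, and its symbol is $v$ viewed as a function on $\S$. It has degree $i$ in the loop filtration, whose graded algebra is $U(\g_e)$. Consequently $U(\g,e)$ is generated by $\Theta(\cc)$ and the image of a graded $C$-stable complement to $[\n,\n]$ in $\n$.

Let $V$ be finite dimensional and irreducible, and let $C_V\supseteq C^\circ Z(G)$ be the stabiliser of its isomorphism class. By \cite{Lo1}, $I_V$ determines $V$ up to a twist by $C$, and
\begin{equation}\label{mult}\mult(U(\g)/I_V)=[C:C_V](\dim V)^2.\end{equation}
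The group $C_V$ acts projectively on $V$, with a Schur multiplier $\psi_V$. Let $d_V$ be the greatest common divisor of the dimensions of the projective representations of $C_V$ with this multiplier. Taking determinants shows that $d_V=1$ only if $\psi_V$ is trivial. By \cite[Theorem~1.2]{LP},
\begin{equation}\label{lp}\rk(U(\g)/I_V)\le\dim V/d_V.\end{equation}

\subsection{}\label{ind}
Let $\m$ be a Levi subalgebra with centre $\mathfrak z$, and let $I_0=I_{V_0}$ be a completely prime primitive ideal of $U([\m,\m])$. For $\zeta\in\mathfrak z^*$, the induced ideal $I_\zeta\subset U(\g)$ is primitive and completely prime \cite{Co}, and it belongs to the induced orbit $\O$. Losev's induction \cite[Section~6]{Lo2} gives an algebraic family of $U(\g,e)$-modules $V_\zeta$ of dimension $\dim V_0$ with $I_{V_\zeta}=I_\zeta$.

\begin{lem}\label{gen}
If $\dim V_0=2$ and $|\Gamma|\le2$, then $V_\zeta$ is irreducible for very general $\zeta$.
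\end{lem}
\begin{proof}
The algebra $U(\g)/I_\zeta$ embeds in the Harish-Chandra bimodule induced from $A_0=U([\m,\m])/I_0$, whose multiplicity is at least $\mult(A_0)\ge4$; see \cite{Vo}. Exactly one composition factor of $A_0$ has full support. When no root outside $\m$ is integral, induction preserves irreducibility \cite{SV}, so the same is true of the induced bimodule. Hence $\mult(U(\g)/I_\zeta)\ge4$. Each composition factor $V'$ of $V_\zeta$ has $I_{V'}=I_\zeta$, so $\dim V'\neq1$ by (\ref{mult}).
\end{proof}

\section{\bf Goldie ranks and Schur multipliers}
In this section $\g$ is any simple Lie algebra.

\begin{prop}\label{goldie}
Equality holds in {\rm(\ref{lp})}. In particular, $I_V$ is completely prime if and only if $\dim V=d_V$.
\end{prop}

\subsection{}
Put $A=U(\g)/I_V$ and $m=\mult(A)/\rk(A)$. Multiplicity is additive and vanishes on torsion $A$-modules. So $m$ is an integer dividing the multiplicity of every finitely generated $A$-module. Let $F$ be a projective representation with multiplier $\psi_V$, and consider the $C$-equivariant $U(\g,e)$-module $Y=\mathrm{Ind}_{C_V}^C(V\otimes F^*)$. By (\ref{mult}) and (\ref{lp}), it suffices to prove that $m$ divides $\dim Y$.

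Let $\U$ be the central reduction of $U(\g)$ mapping onto $A$. We choose forms of our objects over a finitely generated ring $R\subset\C$, which we enlarge finitely many times. There are homomorphisms $R\to\mathbb F_p$ for arbitrarily large $p$. We fix one at the end, with $p>m$, and put $\Bbbk=\overline{\mathbb F}_p$. By generic freeness we may assume that good filtrations, supports and multiplicities of finitely many given modules are compatible with reduction.

Let $k\in\{\C,\Bbbk\}$. An {\it equivariant module} is a finitely generated module with a compatible rational action of $G_k$. The equivariant $\U_k$-modules have a Grothendieck group $K(\U_k)$. It is a module over the Noetherian character ring $R(G)$.

Let $\mathbf K$ be the Grothendieck group of equivariant coherent sheaves on the nilpotent cone over $k$. By \cite{Bez,Ach}, after forgetting the grading, it has two bases: the direct images of the dominant line bundles on $T^*(G/B)$, and the simple perverse coherent sheaves. The first basis shows that specialisation identifies the $R(G)$-modules $\mathbf K$ for $\C$ and $\Bbbk$. The second shows that the Grothendieck group of $\overline\O_k$ embeds in $\mathbf K$.

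For an equivariant $U(\g_k)$-module $M$ with nilpotent associated variety, put $\cl(M)=[\gr M]\in\mathbf K$. For any given $M$ over $\C$ we may assume that $\cl(M_\Bbbk)=\cl(M)$. Over $\C$, the class $\cl(M)$ determines the multiplicities of the $G$-module $M$, which are finite.

\subsection{}
\begin{lem}\label{span}
There are equivariant $\U$-modules $N_1,\dots,N_r$ whose classes generate $K(\U_k)$ over $R(G)$, both for $k=\C$ and for $k=\Bbbk$.
\end{lem}
\begin{proof}
First let the central character be regular. Then $\U_k=\Gamma(\D)$ for a sheaf $\D$ of twisted differential operators on $G/B$ without higher cohomology. Moreover $R\Gamma$ is an equivalence of bounded derived categories, by the Beilinson--Bernstein theorem and \cite[Theorem~3.2]{BMR}.

Resolve an equivariant module $M$ by modules $\U_k\otimes E$, with $E$ a finite dimensional $G_k$-module, and localise. The resulting complex has acyclic terms and bounded cohomology. Truncating it shows that $[M]$ comes from the Grothendieck group of equivariant coherent $\D$-modules.

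That group is spanned by the modules $\D\otimes\O(\nu)$. Indeed, take a filtered resolution by modules $\D\otimes\mathcal V$ with $\mathcal V$ an equivariant vector bundle. As $T^*(G/B)$ is smooth, some syzygy has locally free associated graded. The lowest term of its filtration generates a submodule of the form $\D\otimes\mathcal V$, and the quotient again has locally free associated graded, of smaller rank. Finally, each $\mathcal V$ is filtered by line bundles.

Over $R(G)$ finitely many weights $\nu$ suffice, independently of $k$. We may shift them so that $\O(\nu)$ has no higher cohomology on $T^*(G/B)$ over $R$. The modules $\Gamma(\D\otimes\O(\nu))$ then commute with reduction, and we take them as the $N_i$.

In general, a dominant Verma module for $\U$ is a summand of $E\otimes M'$, where $M'$ is a dominant Verma module for a regular central reduction $\U'$. The $\g$-finite endomorphisms of a Verma module come from $U(\g)$ \cite[7.25]{Ja}. Therefore $\U=\epsilon(\End E\otimes\U')\epsilon$ for a $G$-invariant idempotent $\epsilon$, and we may assume this over $R$. The functor $M\mapsto\epsilon(E\otimes M)$ is exact and essentially surjective on equivariant modules. So it carries generators of $K(\U'_k)$ to generators of $K(\U_k)$.
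\end{proof}

\begin{lem}\label{lift}
The multiplicity of every equivariant $A_\Bbbk$-module is divisible by $m$.
\end{lem}
\begin{proof}
Equivariant $\U$-modules are Harish-Chandra bimodules. They have finite length and projective covers, and the split Grothendieck group of the projectives is finitely generated over $R(G)$ \cite{BG}. Choose projectives $P_1,\dots,P_s$ generating the submodule spanned by those $P$ with $I_VP=P$. Choose also simple modules $L_1,\dots,L_t$ generating the submodule $K_A\subset K(\U)$ spanned by the simple modules killed by $I_V$.

Each $P_j$ is cut out of some $\U\otimes E_j$ by an invariant idempotent, which we define over $R$. The exact functor $\theta_j=\mathrm{Hom}_{\U_k}(P_{j,k},-)$ is then a summand of $E_j^*\otimes-$ with its diagonal $\g_k$-action. We may assume that $I_VP_j=P_j$ over $R$, and that $\cl$ commutes with reduction on all $N_i$, $\theta_jN_i$ and $L_l$.

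Let $M$ be an equivariant $A_\Bbbk$-module. Write $[M]=\sum a_i[N_{i,\Bbbk}]$ with $a_i\in R(G)$, and put $x=\sum a_i[N_i]\in K(\U)$. As $\theta_jM=0$, we get $\cl(\theta_jx)=0$ for all $j$. Hence $\dim\mathrm{Hom}_\U(P,x)^G=0$ for every projective $P$ with $I_VP=P$.

This applies to the projective cover of any simple module not killed by $I_V$. So no such module occurs in $x$, and $x=\sum b_l[L_l]$ with $b_l\in R(G)$. Therefore $\cl(M)=\sum b_l\,\cl(L_{l,\Bbbk})$, and this equality holds in the Grothendieck group of $\overline\O_\Bbbk$. It follows that $\mult(M)=\sum\dim(b_l)\,\mult(L_l)\in m\Z$.
\end{proof}

\subsection{}
We now prove Proposition~\ref{goldie}. Let $Q$ be the quotient of $U(\g)$ by the left ideal generated by all $x-(e,x)$ with $x\in\g({\le}-2)$. By \cite{GG}, $U(\g,e)=Q^{G(<0)}$ and $\gr Q=\C[G({<}0)\times\S]$.

The $G({<}0)$-fixed vectors of $\widetilde Y=Q\otimes_{U(\g,e)}Y$ form the space $1\otimes Y$. This space embeds in the Skryabin module of $Y$, a quotient of $\widetilde Y$ killed by $I_V$. So the stable subspace $I_V\widetilde Y$ has no nonzero fixed vector, and hence is zero.

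Let $x_1,\dots,x_n$ be a homogeneous basis of $\mathfrak x=[f,\g]\cap\g({\ge}-1)$. In the Kazhdan filtration, $\gr\widetilde Y=S(\mathfrak x)\otimes Y$. This remains true over $R$ once $R$ contains the coefficients expressing $\g_eY$ in this basis. The central elements $x_i^p-x_i^{[p]}$ have symbols $x_i^p$ and span a $C_\Bbbk$-stable space. So the quotient $Y'$ of $\widetilde Y_\Bbbk$ by these elements is a $C_\Bbbk$-equivariant $A_\Bbbk$-module of dimension $p^n\dim Y$.

Any $p$-character $\eta$ of $Y'$ lies in $\S_\Bbbk$ by construction. It is nilpotent because the central character is given by an $\mathbb F_p$-rational weight. Its orbit has dimension at most $\dim\O$, the Gelfand--Kirillov dimension of $A_\Bbbk$. Hence $\eta=e$.

Let $Y''$ be a simple equivariant subquotient of $Y'$. It is a module over the largest semisimple quotient $\overline A$ of $A_\Bbbk$ with $p$-character $e$. The unipotent radical of $G_{\Bbbk,e}$ is connected, so it acts on $\overline A$ by conjugation through a unique homomorphism to $\overline A^\times$. By uniqueness this homomorphism is $C_\Bbbk$-equivariant. It therefore makes $Y''$ equivariant under $G_{\Bbbk,e}$.

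Let $M$ be the space of sections of the vector bundle $G_\Bbbk\times^{G_{\Bbbk,e}}Y''$ on $\O_\Bbbk$, with $(a\phi)(g)=(g^{-1}a)\phi(g)$ for $a\in A_\Bbbk$. The $p$-centre acts through $\Bbbk[\overline\O]^p$. Over this ring $M$ is finitely generated, since the boundary of $\O$ has codimension at least $2$, and it has rank $p^{\dim\O}\dim Y''$. Passing to a good filtration gives $\mult(M)=\dim Y''$.

By Lemma~\ref{lift}, $m$ divides each $\dim Y''$, and hence $p^n\dim Y$. As $p>m$, it divides $\dim Y$.\qed

\section{\bf The case of orbits with only Losev--Premet ideals}
From now on $\g$ is exceptional.

\begin{prop}\label{fourteen}
If $I_V$ is completely prime and $\dim V>1$, then $\O$ is in Table~3.
\end{prop}

By Proposition~\ref{goldie}, it suffices to consider modules with $\dim V=d_V$ and $\psi_V\ne1$.

\subsection{}\label{triv}
Suppose that $V$ integrates to $C^\circ$ after a twist by a $C_V$-invariant character of $\cc$. Then $\psi_V$ comes from a central extension of the finite group $C_V/C^\circ$, in which the preimage of $Z(G)$ is central. If $\Gamma$ has cyclic Sylow subgroups, the extension is abelian over each Sylow subgroup, so $\psi_V=1$. The condition on $\Gamma$ fails only for $\sf F_4(a_3)$ and $\sf E_8(a_7)$.

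The group $[C^\circ,C^\circ]$ is simply connected except for the eleven orbits of Table~3 with $\cc$ semisimple. This is read off from \cite{Al}, or from the root data in \cite{LT} by testing whether the coroots of $\cc$ span a saturated sublattice of the coroot lattice of $\g$.

Leave these eleven orbits aside, and put $S=C^\circ/[C^\circ,C^\circ]$. For some $\kappa\in\mathrm{Lie}(S)^*$, the twist of $V$ by $-\kappa$ integrates to a representation $\pi$ of $C^\circ$. If $S=1$ or $C_V=C^\circ Z(G)$, then $\kappa$ is invariant. There remain $\sf F_4(a_3)$, $\sf E_8(a_7)$ and the orbits with $S\ne1$ and $\Gamma\ne1$, namely
\begin{align*}
\sf E_6:&\ \sf D_4(a_1);\\
\sf E_7:&\ \sf A_2+A_1,\ A_3+A_2,\ A_4,\ D_5(a_1),\ E_6(a_1),\ A_4+A_1;\\
\sf E_8:&\ \sf A_4+A_1,\ D_7(a_2),\ E_6(a_1)+A_1,\ A_3+A_2,\ A_4+2A_1,\ D_5+A_2,\ D_7(a_1).
\end{align*}
The last three are in Table~3.

\subsection{Type $\sf(E_6,D_4(a_1))$}
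The nonzero weights of the torus $C^\circ$ on $\g$ form a root system of type $\sf A_2$ with Weyl group $\Gamma$. The character group of $C^\circ$ is its weight lattice. If $\kappa$ is a weight of $V$, then $w\kappa-\kappa$ lies in the root lattice for all $w\in C_V$.

If $C_V$ contains an element inducing a $3$-cycle, this forces $\kappa$ into the weight lattice. If $C_V$ induces a single reflection, $\kappa$ lies in the weight lattice modulo a vector fixed by that reflection. In both cases \ref{triv} gives $\psi_V=1$.

\subsection{Types $\sf E_7$ and $\sf E_8$ with $S\ne1$}\label{tori}
Here $\Gamma$ has order $2$ and is generated by an element $\sigma$ inverting $S$. Both $Z(G)$ and $\sigma^2$ lie in $C^\circ$. We may assume that $C_V=C$. Inducing from $C^\circ$ shows that $d_V\le2$.

The operator representing $\sigma$ conjugates $\pi(g)$ to $\pi(\sigma g\sigma^{-1})\chi(g)$, where $\chi$ is a character of $S$ with differential $\pm2\kappa$. This operator commutes with $\pi(g)$ when $g\in Z(G)$ or $g=\sigma^2$, so $\chi(g)=1$ for such $g$. If these elements generate the $2$-torsion of $S$, then $\kappa$ is a character of $S$, and $\psi_V=1$ by \ref{triv}.

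For the first five orbits in $\sf E_7$, the torus $S$ has rank one. The group $[C^\circ,C^\circ]$ is conjugate into $\sf E_6$, so $Z(G)$ maps nontrivially to $S$.

For $\sf(E_7,A_4+A_1)$ and the first three orbits in $\sf E_8$, the extension $C/Z(G)\to\Gamma$ does not split \cite[Introduction]{FJLS}. In the first case $C^\circ$ is a torus of rank two and $\sigma^2\notin Z(G)$. In the other three $S$ has rank one and $[C^\circ,C^\circ]$ is trivial or $SL_3$. Choosing $\sigma$ to preserve a pinning of this group, we see that $\sigma^2$ is nontrivial in $S$. So $\psi_V=1$ for all nine orbits.

\subsection{Type $\sf(E_8,A_3+A_2)$}
Write
$$\g=\so_5\oplus\so_{11}\oplus(5\otimes11)\oplus(4\otimes32),$$
and $e=e_1+e_2$ with $e_1$ regular in $\so_5$ and $e_2$ of type $(3^2,1^5)$. Then $\cc=\mathfrak{sp}_4\oplus\C$. With subscripts denoting weights of the centre,
$$11=[3]_{\pm2}\oplus5,\qquad 32=([3]_{\pm1}\oplus[1]_{\mp3})\otimes\C^4.$$
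The characters of $S$ are the even weights.

If $\dim V=d_V=2$, then $\mathfrak{sp}_4$ acts trivially and the two weights of $V$ differ by some $\nu\equiv2\pmod4$. As $V$ is irreducible, $\n^\ab$ must contain an $\mathfrak{sp}_4$-invariant of weight $\nu$. The only candidates are the three highest vectors in $[5]\otimes[3]_2$.

The upper two are obtained from the lowest by applying $\mathrm{ad}\,e_1$. Let $u\in[4]\otimes[3]_1$ be the highest vector of degree $1$. It has rank $3$ as a tensor, so $\Lambda^2u$ has a nonzero component in $[5]\otimes\Lambda^2[3]$. Hence the lowest candidate lies in $[u\otimes\C^4,u\otimes\C^4]$. All three vanish in $\n^\ab$, and $V$ does not exist.

\subsection{Types $\sf(F_4,F_4(a_3))$ and $\sf(E_8,E_8(a_7))$}
Here $C$ is $S_4$ or $S_5$. Suppose that $\psi_V\ne1$. Then $\psi_V$ is nontrivial on a Sylow $2$-subgroup $P$ of $C_V$, which is a four-group or dihedral of order $8$.

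Let $\gamma$ be a double transposition central in $P$. Its centraliser $D$ in $C$ is dihedral of order $8$, and $D\cap C_V=P$. Let $\varepsilon$ be the character of $D$ whose kernel is cyclic of order $4$. If $\hat\gamma$ represents $\gamma$ on $V$, then $P$ acts on $\hat\gamma$ by conjugation through $\varepsilon|_P$.

The functional $t(a)=\mathrm{tr}(\hat\gamma a)$ on $U(\g,e)$ satisfies $t(ab)=t(\gamma(b)a)$. Its translates under $D/P$ come from non-isomorphic modules and are linearly independent. So some nonzero functional with this property transforms under $D$ by $\varepsilon$.

Take its first nonzero term in the Kazhdan filtration. This is a functional on $\C[\S]$ which factors through $\C[\S^\gamma]$ and kills brackets of $\gamma$-invariant functions. Now $\S^\gamma$ is the Slodowy slice of $\g^\gamma$, compatibly with Poisson brackets \cite{To}. The Poisson traces on the nilpotent part of a slice are canonically the top homology of the Springer fibre \cite{ES}. By the graded Nakayama lemma, $\varepsilon$ occur in the Springer correspondence for $(\g^\gamma,e)$.

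By \cite{So}, this pair is $(\so_9,(5,3,1))$ or $(\so_{16},(7,5,3,1))$. The elements of order $4$ in $D$ change sign on the blocks of sizes $5$ and $1$. So $\varepsilon$ is the character which alternates along the blocks. It is cuspidal \cite[\S13]{Lu}, and so does not occur in the Springer correspondence. This contradiction completes the proof of Proposition~\ref{fourteen}.\qed

\section{\bf Construction of the fifteen ideals}
We construct a module $V$ for each entry of Table~1. None of them integrates to $C^\circ$, and in each case $\cc$ has no nonzero $C_V$-invariant character. So $\psi_V\neq1$. Since $\dim V$ is prime, $d_V=\dim V$, and $I_V$ is completely prime.

\subsection{}\label{hw}
Take $\l$ standard, with simple roots $\Pi_0$ in Bourbaki's numbering. A bar denotes restriction to $\t_e$. Let $\bar\rho_e$ be half the sum of the positive $\t_e$-weights of $\g_e$, and let $J(\mu)$ be the annihilator of the simple module of highest weight $\mu-\rho$. Suppose that
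\begin{itemize}
\item[(A)] the simple $\l$-module of highest weight $\mu-\rho$ has annihilator associated with the orbit of $e$ in $\l$;
\item[(B)] the associated variety of $J(\mu)$ has codimension $\dim\g_e$ in $\g$.
\end{itemize}
Then $J(\mu)=I_V$, where $V$ has highest $\t_e$-weight $\omega=\bar\mu-\bar\rho_e$, and its highest weight space is an irreducible $U(\l,e)$-module; see \cite[5.1]{Lo2} and \cite[2.6]{P14}. For $e$ regular in $\l$ that space is a line, and (A) says that $\mu$ takes no positive integer value on a positive coroot of $\l$.

In Table~2, $\mu$ is written in fundamental weights and $\bar\rho_e$ in the nonzero $\bar\alpha_i$. The system of integral coroots is $\Phi_\mu$.

\begin{center}\scriptsize
{\sc Table 2}\\[2pt]
\setlength{\tabcolsep}{3pt}\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
&orbit&$\Pi_0$&$\bar\rho_e$&$\mu$&$\omega$&$\Phi_\mu$\\\hline
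1&$\sf F_4,A_1+\widetilde A_1$&2,4&$(4,10)$&$\frac12(1,1,1,1)$&$\frac12\bar\alpha_3$&$\sf C_3A_1$\\
2&$\sf E_7,A_2+2A_1$&2,3,5,6&$(7,19,\frac{11}2)$&$\frac12(1,1,1,2,-1,-1,4)$&$\frac12(\bar\alpha_4+\bar\alpha_7)$&$\sf D_6A_1$\\
3&$\sf E_8,A_2+2A_1$&2,3,5,6&$(20,58,25,13)$&$\frac12(1,1,1,1,0,1,1,2)$&$\frac12\bar\alpha_4$&$\sf E_7A_1$\\
4&$\sf E_8,A_3+A_2+A_1$&1,2,3,5,6,7&$(\frac{75}2,\frac{17}2)$&$\frac14(1,2,2,-1,2,1,2,2)$&$\frac12\bar\alpha_4$&$\sf A_7A_1$\\
5&$\sf E_8,D_4(a_1)+A_2$&2,3,4,5,7,8&$(12,22)$&$\frac13(1,1,1,1,0,1,1,1)$&$\frac23\bar\alpha_1+\bar\alpha_6$&$\sf E_6A_2$\\
6&$\sf E_8,A_4+A_2$&1,2,3,4,6,7&$(25,7)$&$\frac12(0,0,1,0,1,0,1,1)$&$\frac12\bar\alpha_5$&$\sf E_7A_1$\\\hline
\end{tabular}
\end{center}

Let $\mu$ be dominant for $\Phi_\mu$. In the reductive Lie algebra with roots $\Phi_\mu$ and the rank of $\g$, let $e'$ be regular in the Levi subalgebra on which $\mu$ is singular. If $e'$ is special, the codimension in (B) is the dimension of the centraliser of $e'$; see \cite{BV} and \cite[Proposition~5.3.2]{Lo2}.

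All lines except the second are dominant. We have $e'=0$ in lines 1 and 4. In lines 3 and 5, $e'$ is minimal in the first factor. In line 6 it has type $\sf A_2+2A_1$ in $\sf E_7$. In line 2, $\mu$ is the reflection of $\frac12(1,1,1,0,1,1,2)$ in $\alpha_5+\alpha_6$. This is a simple root of $\sf D_6$ adjacent to the singular root $\alpha_4$, so the reflection does not change the dimension \cite[10.10]{Ja}. The six codimensions are thus $24,51,102,66,64,54$, as required.

Condition (A) is immediate except in line 5. There the factor $\sf A_2$ of $\l$ has no integral roots. The factor $\sf D_4$ has integral system $\sf A_2$ with one singular simple root, which gives the subregular orbit.

A weight dominant for $\cc$ has non-negative coordinates in the $\bar\alpha_i$, and in line 5 the weight $\frac23\bar\alpha_1$ is not dominant. So $\omega$ is the only dominant weight of $V$. Outside line 5 this gives $\dim V=2$, and the indices $2/|2\omega|^2$ are $8,2,6,24,15$. In line 5, $V$ is a multiple of a three-dimensional $\cc$-module. We shall see in \ref{pgl3} that $\dim V=3$.

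The same check applies to the restrictions of these weights to the following standard Levi subalgebras:
\begin{itemize}
\item line 1 to $\sf C_3$, with integral system $\sf 3A_1$;
\item lines 2 and 3 to $\sf D_6$, with $\sf D_4+2A_1$;
\item line 3 to $\sf D_7$ and $\sf E_7$, with $\sf D_5+2A_1$ and $\sf D_6+A_1$;
\item line 4 to $\sf E_7$, with $\sf 2A_3+A_1$.
\end{itemize}
We have now constructed twelve ideals. The one for $\sf C_3$ is Premet's example \cite{P11}; for the classical ones compare also \cite{Mc}. Note that the two weights for $\sf D_6$ have different squared lengths, $\frac{17}2$ and $10$. So do the two for $\sf(E_7,A_2+2A_1)$, namely $33$ and $\frac{69}2$.

\subsection{}
There remain $\sf A_4+2A_1$, $\sf A_4+A_2$ and $\sf A_6$ in $\sf E_8$, with $\a$ of index $2,1,1$. Adding to $e$ a nonzero nilpotent element of $\a$ gives an element of the orbit $\O'=\sf A_4+A_2$, $\sf A_4+A_2+A_1$ or $\sf A_6+A_1$, respectively. We have $\dim\O'=\dim\O+2$, and $C$ is transitive on the components of $\S\cap\overline{\O'}$ \cite{FJLS}. So this slice is $e+\mathcal N$, where $\mathcal N$ is the nilpotent cone of $\a$.

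The orbit $\O'$ is simply connected and is Richardson for a maximal parabolic subgroup $P$. Consider the differential operators on $G/P$ twisted by an indeterminate $t$, and apply the Hamiltonian reduction defining $U(\g,e)$. We obtain a filtered $\C[t]$-algebra with a $C$-equivariant homomorphism from $U(\g,e)$.

Its graded algebra consists of the functions on the preimage of $\S$ in $G\times^P[\mathfrak p,\mathfrak p]^\perp$. This is a flat deformation of $\C[\mathcal N]$, smooth for $t\ne0$. The algebra is therefore $U(\a)[t]/(\Omega-q(t))$, where $\Omega$ is the Casimir element and $q$ has degree $2$. For suitable $t$ it has a two-dimensional irreducible module. This module is unique, hence $C$-stable, and we take it as $V$.

\section{\bf The case of the fourteen remaining orbits}
\subsection{}
Let $I_V$ be completely prime with $\dim V>1$, and put $H=C_V$. Let $F$ be $V$ regarded as a $\cc$-module and a projective representation of $H$. It is irreducible, since $\dim V=d_V$.

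If $\cc$ is semisimple, the groups $C^\circ$ in Table~3 show that $F$ is the natural module of an ideal $\a\cong\sl_2$ or $\sl_3$, and does not integrate to $C^\circ$. This leaves two choices when $C^\circ$ is $SO_4$ or $SL_2\times SO_4$, and otherwise one. (For $PGL_3$, the group $\Gamma$ interchanges the two natural modules.) If $\cc$ is not semisimple, then $H=C$ and $\dim F=2$ by \ref{tori}.

Let $\M_F$ be the affine scheme of $H$-equivariant homomorphisms $\phi\colon U(\g,e)\to\End F$ extending the action of $\cc$. Let $B_F$ be the coordinate ring of the scheme of $H$-equivariant Lie homomorphisms $\n\to\sl(F)$. If $\n^\ab$ and $\sl(F)$ have no common constituent, then $B_F=\C$.

Choose homogeneous $H$-invariants $c_1,\dots,c_k$ lifting a basis of $(\n^\ab)^H$. We regard them as functions on $\M_F$ via $\phi\circ\Theta$. Their degrees are given in \cite{dG}.

\begin{lem}\label{par}
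For the loop filtration, $\gr\C[\M_F]$ is a quotient of $\C[c_1,\dots,c_k]\otimes B_F$.
\end{lem}
\begin{proof}
Use the entries of $\phi\circ\Theta$ as coordinates. The leading terms of the commutation relations say that this map is a Lie homomorphism on $\n$. Such a homomorphism is the sum of an invariant character and a homomorphism to $\sl(F)$.
\end{proof}

We shall use three elementary sources of commutators.
\begin{itemize}
\item[(i)] If $e=e_1+e_2$ acts on $[a]\otimes[b]$, then $e_1$ takes each highest vector to a nonzero multiple of the next one.
\item[(ii)] If $e_1+e_2\in\sl_{a+b}$ has blocks of sizes $a>b$, then $e_1^j-e_2^j\in[\n,\n]$ for $j\ge a-b$. These are brackets of maps between the two blocks.
\item[(iii)] For $e_1$ regular in $\so_9$ or $\so_{11}$, the spin module is $[11]\oplus[5]$ or $[16]\oplus[10]\oplus[6]$. The matrix cube of $e_1$ takes the highest vector of the second summand to a nonzero multiple of that of the first.
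\end{itemize}

\subsection{}\label{rel}
Let $e$ be even, and let $s\in\g(0)$ have centraliser $\g(0)$. Then $e+s$ is conjugate to $s$ under $G({>}0)$, and to a point $x\in\S$ under $G({<}0)$. The conjugating elements are unique, so they commute with $C$.

The Poisson structure of $\S$ vanishes at $x$, and its linearisation is $\g_x\cong\g(0)$. Taking differentials at $x$ gives a $C$-isomorphism $\g_e\to\g(0)$, $v\mapsto v^0$. It is the identity on $\cc$, and $d_x\{v,w\}=[v^0,w^0]$.

Let $N_i$ be the sum of the isotypic components of $\g_e(i)$ which do not occur in $\End F$. In every application below, either $\g_e(2)=\g_e(2)^H\oplus N_2$, or $\cc=\t_e$ and the zero weight space of $\g_e(2)$ is $H$-fixed.

\begin{lem}\label{lin}
Suppose that $[N_i^0,N_i^0]$ contains an element $x_0\in\t_e$ acting nontrivially on $F$.
\begin{itemize}
\item[(1)] If $i=2$, the $c_j$ of degree $2$ satisfy a non-constant affine linear equation on $\M_F$.
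\item[(2)] Let $i=6$, $(s,s)=0$ and $B_F=\C$. Suppose that $\g_e^H$ has basis $c_1,c_2$, of degrees $2$ and $10$. Then $c_2$ is a polynomial in $c_1$ on $\M_F$.
\end{itemize}
\end{lem}
\begin{proof}
Write $x_0=\sum[v_l^0,w_l^0]$ with $v_l,w_l\in N_i$ of opposite weights. Every $\phi$ kills $r=\sum[\Theta v_l,\Theta w_l]$. The symbol of $r$ has Kazhdan degree $2i+2$, and its differential at $x$ is $x_0$. Only the invariant coordinates can be nonzero at $x$. It follows that the symbol has no linear term.

In case (1), the symbol contains $\sum c_jy_j$ with $y_j\in\cc$ and $\sum c_j(x)y_j=x_0$. All other monomials in $r$ contribute constants to the traceless part of $\phi(r)$. This gives the equation.

In case (2), $c_1(x)$ is proportional to $(s,s)=0$. So the symbol contains a nonzero multiple of $c_2x_0$. By Lemma~\ref{par}, the other monomials contribute polynomials in $c_1$ to the traceless part of $\phi(r)$.
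\end{proof}

For part (1) we take $s=h$. Then $\g_e(i)^0=(\mathrm{ad}f)^{i/2}\g_e(i)$, these spaces are mutually orthogonal, and $[N_2^0,N_2^0]\subseteq\g_e({\le}4)^0$. Invariance of the Killing form gives:
\begin{itemize}
\item[(iv)] If $N\subseteq N_2$ is a self-dual isotypic component on which $\a$ acts nontrivially, then $[N^0,N^0]$ contains a copy of the adjoint module of $\a$.
\end{itemize}
For part (2), the centre of $\g(0)$ will have dimension $2$. Its nonzero isotropic vectors lie on no real line, so any of them serves as $s$.

Below, irreducible $\cc$-modules are denoted by their dimensions, with the factor of smaller index first. Subscripts in decompositions of $\n$ give degrees; see \cite{LT}.

\subsection{The four rigid orbits and type $\sf(E_8,A_4+2A_1)$}
Here $\g_e(1)$ generates $\n$ \cite{dG}. The element $\exp(\pi ih)$ is central in $C^\circ$. It acts by $-1$ on $\g_e(1)$ and trivially on $\End F$. For $\sf A_4+2A_1$ the latter holds because it lies in $[C^\circ,C^\circ]=SL_2$.

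So $\Theta(\g_e(1))$ kills $V$. Thus $V$ is irreducible over $\cc$ and is determined by $F$. For $\sf A_4+2A_1$, the centre of $\cc$ acts by zero because $V$ is $C$-stable. We get only the ideals of Table~1.

\subsection{Type $\sf(E_8,D_4(a_1)+A_2)$}\label{pgl3}
We have $\n=(1+27)_2+(10+\overline{10})_4+8_6$. By (i), applied to $[5]\otimes[3]\subset\so_8$, the last summand lies in $[\n,\n]$. So $B_F=\C$ and $k=1$. By (iv), $\cc\subseteq[N_2^0,N_2^0]$. Hence $\M_F$ has at most one point.

We also see that $U(\g,e)$ is generated by $\Theta(\cc)$, the Casimir element, and submodules of types $27$, $10$ and $\overline{10}$. These submodules kill any module whose restriction to $\cc$ is a multiple of $F$. So the irreducible module in line 5 of Table~2 has dimension $3$.

\subsection{Type $\sf(E_8,A_4+A_2)$}
Here $k=1$ and
$$\n=\big((1,1)+(1,5)+(2,6)\big)_2+\big((1,3)+(1,7)+(2,2)\big)_4+\big((1,5)+(2,4)\big)_6+(1,3)_8.$$
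Apply (ii) to the blocks $(5,3)$ in a subalgebra $\sf A_7$, and to $(3,1)$ in the centraliser of $\sf A_4$. It shows that the zero weight vectors of degrees $4$ and $8$ are commutators. So $B_F=\C$ for both choices of $F$.

For $F=(2,1)$, (iv) gives $\a\subseteq[N_2^0,N_2^0]$.

For $F=(1,2)$, each of $(1,5)$ and $(2,6)$ gives by (iv) a copy of $(1,3)$ in $\g_e({\le}4)^0$. We have $\g(0)=\so_{10}\oplus\sl_3\oplus\C$, with $\C^{10}=(2,2)+(1,5)+(1,1)$. The first copy is orthogonal to the subalgebra $\so_4$ acting on $(2,2)$, and the second is not. They therefore span both copies of $(1,3)$ in $\g_e({\le}4)^0$, and again $\a\subseteq[N_2^0,N_2^0]$.

In both cases $\M_F$ has at most one point.

\subsection{Type $\sf(E_8,A_6)$}
Here $k=2$ and
$$\n=\big((1,1)+(2,2)\big)_{2,10}+(1,3)_{4,8,12}+\big((1,5)+(2,4)\big)_6.$$
In $\so_{14}$ the element $e$ has type $(7,7)$. Its centraliser consists of skew $2\times2$ matrices in degrees $0,4,8,12$ and symmetric ones in degrees $2,6,10$. So the three copies of $(1,3)$ in $\n$ are commutators, and $B_F=\C$.

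The derived algebra of $\g(0)$ is $\so_8\oplus\sl_3$, with $\C^8=(2,2)+(1,3)+(1,1)$. So $\cc$ lies in a subalgebra ${\sf G_2}\oplus\sl_3$, and $N_6^0$ is the odd part of the symmetric pair $({\sf G_2}\oplus\sl_3,\so_4\oplus\so_3)$. Hence $\cc\subseteq[N_6^0,N_6^0]$, and Lemma~\ref{lin}(2) embeds $\M_F$ in an affine line. For $F=(2,1)$, (iv) and Lemma~\ref{lin}(1) leave at most one point.

\subsection{Type $\sf(E_8,D_5+A_2)$}\label{so7}
In this case and the next, $C=O_2$, and $F$ has weights $\pm\nu/2$ with $\nu$ odd. Irreducibility forces $\nu$ to be a weight of $\n^\ab$. Conjugation by $\mathrm{diag}(1,-1)$ is an involution $\iota$ of $\M_F$ which preserves isomorphism classes. By \cite{dG}, the zero weight space of $\n^\ab$ is spanned by the components $e_1,e_2$ of $e$, together with $e_1^3$ in the next case. These are $C$-invariant.

Write $e=e_1+e_2\in\so_9\oplus\so_7$, with $e_1$ regular and $e_2$ of type $(3,3,1)$. The weight spaces of $\g$ for the weights $1,2,3,4$ are
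$$([11]+[5])\otimes[3],\qquad([9]+[1])\otimes[3],\qquad[11]+[5],\qquad[3].$$
Let $X_\pm,Y_\pm,Z_\pm\in\g_e(2)$ have weights $\pm1,\pm2,\pm4$.

By (i) and (iii), the weight $1$ part of $\n^\ab$ is spanned by $X_+$. The bracket with $Y_+$ contracts the factor $[3]$, so $[X_+,Y_+]$ is the highest vector of $[5]$ in weight $3$. By (iii), $3$ is therefore not a weight of $\n^\ab$.

Thus $\nu=1$, and $B_F$ is generated by the coefficient $u$ of the image of $X_+$. The zero weight space of $\g_e(4)$ is spanned by $[Z_+,Z_-]$, which maps to zero. So $[X_+,X_-]$ maps to zero, and $u^2=0$. Hence $B_F^\iota=\C$.

We have $\so_7(0)=\mathfrak{gl}_2\oplus\so_3$. Its root vectors are $Z_\pm^0$ and $Y_\pm^0$, and $\t_e$ lies in its derived algebra. So Lemma~\ref{lin}(1) applies. As $k=2$, the quotient $\M_F/\iota$ embeds in an affine line.

\subsection{Type $\sf(E_8,D_7(a_1))$}
Write $e=e_1+e_2\in\so_{11}\oplus\so_5$, with $e_1$ regular and $e_2$ of type $(3,1,1)$. The degrees in $\n$ are as follows:
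$$\text{weight }0:\ 2,2,6,8,10,10,12,14,18;\quad\ \pm1:\ 4,6,8,10,14,16;\quad\ \pm2:\ 2,10.$$
So $\nu=1$. The weight $1$ space of $\g$ is $([16]+[10]+[6])\otimes[2]$. By (i) and (iii), $B_F$ is generated by coefficients $u,v$ of degrees $4$ and $8$.

The zero weight vector of degree $12$ lies in $[e_1,\n]$ by (i), and $e_1$ maps to zero in $\sl(F)$. So $uv=0$. There is no zero weight vector of degree $16$, so $v^2=0$. There is no vector of weight $1$ and degree $12$, so $u^3=0$. Hence $B_F^\iota$ is spanned by $1$ and $u^2$.

Here $k=3$. The space $N_2^0$ is spanned by the root vectors of $\so_3\subset\so_5(0)$, so Lemma~\ref{lin}(1) applies. Therefore $\M_F/\iota$ embeds in a flat double cover of an affine plane.

\subsection{Types $\sf(E_8,D_5(a_1)+A_1)$ and $\sf(E_7,D_5(a_1)+A_1)$}
In $\sf E_7$, write $\g={\sf G_2}\oplus\mathfrak{sp}_6\oplus(7\otimes14)$ and $e=e_1+e_2$, with $e_1$ regular in $\sf G_2$ and $e_2$ of type $(2^3)$. Then
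$$\n=(1+1+5)_2+3_4+(3+5)_6+3_8+1_{10}.$$
In $\sf E_8$ this is the part of $\n$ fixed by the factor $SL_2$.

The three adjoint modules come from $[7]\otimes[3]$. By (i), the upper two lie in $[e_1,\n]$ and map to zero in $\sl(F)$. So $B_F$ is generated by the coefficient $u$ of $3_4$. Since $[3_4,3_4]\subseteq3_8$, we have $u^2=0$.

In $\sf E_8$, $k=1$. In $\sf E_7$, $k=2$, and Lemma~\ref{lin}(1) applies because $N_2^0$ consists of the traceless symmetric matrices in $\mathfrak{sp}_6(0)=\mathfrak{gl}_3$. In both cases $\M_F$ embeds in a flat double cover of an affine line.

\subsection{Type $\sf(E_7,A_3+A_2+A_1)$}
Here $\n=(1+5+9)_2+(3+7)_4+5_6$ and $k=1$. Apply (ii) to the blocks $(4,2)$ in a subalgebra $\sf A_5+A_2$, and to $(3,1)$ in $\sf 2A_3+A_1$. The zero weight vectors of degree $4$ are then commutators, so $B_F=\C$.

The summand of $e$ of type $\sf A_2$ has type $(3,3,1)$ in the reductive centraliser $\so_7$ of the remaining summand. So Lemma~\ref{lin}(1) applies as in \ref{so7}, and $\M_F$ has at most one point.

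\subsection{Type $\sf(F_4,B_3)$}
Here $\n=1_2+5_6+1_{10}$, so $B_F=\C$. The derived algebra of $\g(0)$ is $\sl_3=\cc\oplus N_6^0$. By Lemma~\ref{lin}(2), $\M_F$ embeds in an affine line.

\subsection{Proof of Theorems A and B}
The ideals listed in Theorem~A are completely prime by Proposition~\ref{goldie}, Section~5 and \ref{ind}. Conversely, let $I_V$ be completely prime with $\dim V>1$. Its orbit is in Table~3. If $\M_F$ has at most one point, that point was constructed in Section~5.

In each remaining case, $\M_F$ or $\M_F/\iota$ is closed in a finite flat cover of $\mathbb A^n$ of degree $d\le2$. The induced orbits in Table~1 follow from \cite{dGE} and transitivity of induction. Exactly $d$ ideals of that table induce to $\O$ from a proper Levi subalgebra, and its centre has dimension $n$.

By Lemma~\ref{gen} and Proposition~\ref{goldie}, the very general members of the corresponding families $V_\zeta$ belong to $\M_F$. For $\sf A_6$ they belong to $F=(1,2)$, since the other choice gives only one module.

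The central character of $V_\zeta$ is a finite function of $\zeta$. So each family has a closed irreducible image of dimension $n$ in the variety of two-dimensional semisimple $U(\g,e)$-modules. When $d=2$ the two images differ, because the two weights in \ref{hw} have different lengths.

The cover has at most $d$ irreducible components, all of dimension $n$. So these families account for every component. Hence $V\cong V_\zeta$ and $I_V=I_\zeta$ for some member of one of the families. This proves Theorem~A.

The rigid orbits in Table~3 are the four named in Theorem~B. They carry five ideals with $\dim V=2$ and $C_V=C$, which have multiplicity $4$ by (\ref{mult}). Every other completely prime ideal associated with a rigid orbit comes from $\E$. By \cite[Theorem~A]{P14}, $\E=\E^\Gamma$ is non-empty, and is a point exactly when $\g_e$ is perfect. Theorem~B follows.\qed

\medskip
Table~3 summarises the completely prime primitive ideals with $\dim V>1$. Special members of the induced families may be Losev--Premet ideals.

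\begin{center}\small
{\sc Table 3}\\[2pt]
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
Type&orbit&$C^\circ$&$\Gamma$&$\dim V$&single ideals&families\\\hline
$\sf E_8$&$\sf A_2+2A_1$&$(Spin_7\times SL_2)/{\pm1}$&1&2&1&\\
$\sf E_8$&$\sf A_3+A_2+A_1$&$SL_2\times PGL_2$&1&2&1&\\
$\sf E_8$&$\sf D_4(a_1)+A_2$&$PGL_3$&$S_2$&3&1&\\
$\sf E_8$&$\sf A_4+2A_1$&$GL_2$&$S_2$&2&1&\\
$\sf E_8$&$\sf A_4+A_2$&$SO_4$&1&2&2&\\
$\sf E_8$&$\sf D_5(a_1)+A_1$&$SL_2\times PGL_2$&1&2&&2 curves\\
$\sf E_8$&$\sf A_6$&$SO_4$&1&2&1&1 curve\\
$\sf E_8$&$\sf D_5+A_2$&$GL_1$&$S_2$&2&&1 curve\\
$\sf E_8$&$\sf D_7(a_1)$&$GL_1$&$S_2$&2&&2 surfaces\\
$\sf E_7$&$\sf A_2+2A_1$&$SL_2\times SO_4$&1&2&2&\\
$\sf E_7$&$\sf A_3+A_2+A_1$&$PGL_2$&1&2&1&\\
$\sf E_7$&$\sf D_5(a_1)+A_1$&$PGL_2$&1&2&&2 curves\\
$\sf F_4$&$\sf A_1+\widetilde A_1$&$SL_2\times PGL_2$&1&2&1&\\
$\sf F_4$&$\sf B_3$&$PGL_2$&1&2&&1 curve\\\hline
\end{tabular}
\end{center}

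\end{document}
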